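\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\allowdisplaybreaks[1]

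\title{Homogenization with Freely Moving Menisci:\\ The Two-Phase Darcy Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Stokes flow of two immiscible fluids in a periodic porous medium with pore size $0<\e\ll1$.
Both fluids are connected, one of them wets the solid completely, and their sharp interface moves freely under viscous stress, surface tension, and disjoining pressure.
We prove that, along any stable branch of capillary equilibria, the flow converges to the two-phase Darcy law with a saturation-dependent capillary pressure and a symmetric positive definite mobility matrix.
The free-boundary problem has a unique strong solution as long as the Darcy system has a smooth solution on that branch.
After an initial layer of length of order $\e^2|\log\e|$, velocity and pressure converge uniformly with rate $\e$.
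The proof treats the interface in each pore as a stable cell problem driven by the capillary pressure and combines this stability with a two-scale expansion.
\end{abstract}

\section{Introduction}

The flow of two immiscible fluids through soil or rock is usually computed with the law of Muskat and Leverett \cite{MM,Lev}: each fluid obeys a Darcy law with a saturation-dependent mobility, and the difference of the two pressures is a function of the saturation.
For one fluid, Darcy's law is a theorem about the Stokes equations \cite{Tartar,Allaire}.
For two fluids, the passage from the pore scale has, to our knowledge, remained formal.
The obstacle is that the mobilities depend on where the interface lies in each pore, and this interface is the unknown of a free-boundary problem.

In this work, we prove the two-phase law for a periodic medium in the regime of complete wetting.
The wetting fluid then covers the solid, and the attraction of the solid enters the stress balance through a disjoining pressure $W$.
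This augmented Young--Laplace law is a standard description of liquid retention in pores \cite{Philip,TOD}.

\paragraph{Microscopic model and effective equations.}
The pore space, of period $\e$ in the unit torus, is filled by a non-wetting phase $\Omega_\e^-(t)$ and a wetting phase $\Omega_\e^+(t)$.
Their interface $\Gamma_\e(t)$ has normal $n$ pointing into $\Omega_\e^+(t)$, mean curvature $H=\dive n$, and normal velocity $V$.
With the stress $\Sigma_\e=2\e^2\mu^\pm e(u_\e)-p_\e I$, where $e(u)$ is the symmetric gradient, and the jump $\jump z=z^+-z^-$, the microscopic problem is
\begin{equation}\tag{$P_\e$}\label{Pe}
\begin{aligned}
 -\dive\Sigma_\e=f^\pm,\qquad \dive u_\e&=0 &&\text{in }\Omega_\e^\pm(t),\\
 \jump{u_\e}=0,\qquad \jump{\Sigma_\e}n&=\bigl(\e\sigma H+W(x/\e)\bigr)n &&\text{on }\Gamma_\e(t),\\
 V&=u_\e\cdot n &&\text{on }\Gamma_\e(t),\\
 u_\e&=0 &&\text{on the solid.}
\end{aligned}
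\end{equation}
The factor $\e^2$ is the usual Darcy scaling.
The factor $\e$ makes the capillary pressure comparable to the macroscopic pressure differences, so the capillary number of a pore is of order $\e$.
The limit problem is
\begin{equation}\tag{$P_0$}\label{P0}
 \mp\partial_t\theta(\lambda)+\dive q^\pm=0,\qquad
 \binom{q^-}{q^+}=K(\lambda)\binom{f^--\nabla p^-}{f^+-\nabla p^+},\qquad
 \lambda=p^--p^+.
\end{equation}
Here $\theta(\lambda)$ is the volume fraction of the non-wetting phase in the periodic equilibrium with capillary pressure $\lambda$.
The $6\times6$ matrix $K(\lambda)$ is given by a Stokes cell problem in that geometry.

Theorem~\ref{thm:existence} solves \eqref{Pe} on every interval on which \eqref{P0} has a smooth solution, and Theorem~\ref{thm:hom} gives the error estimates.
The viscosities are arbitrary, the saturation may vary by an amount of order one, and the initial interface need only lie within $O(\e)$ of local equilibrium, measured in units of the pore size.
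Proposition~\ref{prop:branch} verifies our geometric hypothesis near every strictly stable equilibrium.
In particular, it holds at large capillary pressure for the van der Waals potential in every smooth periodic pore space with connected boundary.

\paragraph{Previous results and relation to the literature.}
The system \eqref{P0}, including the off-diagonal blocks of $K$, is not new.
Laws of this form were obtained by volume averaging \cite{Whitaker} and by formal two-scale expansions \cite{Auriault,ALB}; see also the survey \cite{Bourgeat}.
Formal upscalings of phase-field models are given in \cite{DR,MK}.

The rigorous results known to us simplify the pore-scale problem.
In \cite{SJPT} the interface is prescribed, \cite{MP} treats one thin channel, and \cite{Schweizer} derives capillary pressure laws for a front in a reduced pore model.
The result of \cite{BM} concerns a diffuse interface and leads to a different limit system.
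Stokes flow has also been homogenized in pores with prescribed evolution \cite{WP} and around spherical grains whose radii follow a reaction \cite{GPPW,EH}.

Closest in method is the recent work of Eden \cite{Eden}, who homogenizes a diffusion problem with membranes of freely changing shape on a short time interval.
There the inclusions are disconnected, there is no flow, and the shapes evolve on the macroscopic time scale.
We are not aware of an earlier proof of \eqref{P0} from a sharp-interface flow with a free interface.

\paragraph{Analytical strategy and main contributions.}
From \cite{Eden} we take the idea of regarding the interface in each cell as a problem driven by a macroscopic scalar field.
As there, a stability estimate controls the shape, and the regularity of the interface comes from maximal regularity at the cell scale, with forcing that has no time derivative.
Two new difficulties appear.
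\begin{itemize}
\item[$(i)$] A meniscus relaxes in a time of order $\e^2$, so we have to pass through $\e^{-2}$ relaxation times.
The driving field is the capillary pressure, and the stability of the cell problem is the coercivity of the linearized Young--Laplace operator (Lemma~\ref{lem:cell}).
We use its quadratic form as an energy.
The terms that could amplify an error are forces of relative size $\e$.
Absorbing them into the viscous dissipation leaves a growth rate $\e^2$ per relaxation time (Proposition~\ref{prop:stab}).
\item[$(ii)$] The interface runs through all cells, and incompressibility couples distant pores instantaneously.
We therefore replace the compactness argument of \cite{Eden} by an expansion to high order.
Its initial layer is nonlocal in the macroscopic variable (Lemma~\ref{lem:layer}).
\end{itemize}
Combining an accurate expansion with a linear stability estimate is a classical scheme for sharp-interface limits \cite{dMS,ABC}.
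The parabolic structure of capillary Stokes flow is known from \cite{GP,PS}, and the Piola transformation is used for evolving pores in \cite{WP}.

\paragraph{Limitations and outlook.}
We work in a periodic medium, without outer boundary and without contact lines.
The theorems cover reversible displacement with two connected phases.
They do not describe Haines jumps, trapping, or hysteresis, which occur where a branch of equilibria ends.
Extending the limit across such points, or to random media, remains open.

\section{Notation, model, and main results}

Periodic means invariant under $\Z^3$, and smooth means $C^\infty$.
We take $\e=1/N$ with $N\in\mathbb N$, put $\T_N=\R^3/N\Z^3$, and write $G_N$ for the image in $\T_N$ of a periodic set $G$.
The macroscopic variable $x$ lies in $\T=\T_1$.
Constants $c,C>0$ do not depend on $\e$, and $\simeq$ denotes equivalence up to such constants.

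\subsection{Microscopic model and assumptions}

We fix $\mu^\pm,\sigma>0$ and $f^\pm\in\R^3$, and assume the following.
\begin{enumerate}[label=\textbf{(A\arabic*)},ref=(A\arabic*),leftmargin=3em]
\item\label{A1} \emph{(Pore space.)} The set $\Omega\subsetneq\R^3$ is open, connected, and periodic, with smooth boundary.
The function $W$ is smooth and periodic on $\Omega$; it may blow up at $\partial\Omega$.
\item\label{A2} \emph{(Phases.)} A smooth periodic surface $\Gamma\subset\Omega$, closed in $\R^3$, separates $\Omega$ into two connected periodic sets $\Omega^\pm$.
Its normal $\nu$ points into $\Omega^+$.
\item\label{A3} \emph{(Branch of equilibria.)} There are an open interval $J$ and a smooth family $(\Theta_\lambda)_{\lambda\in J}$ of diffeomorphisms of $\R^3$ such that $\Theta_\lambda-\mathrm{id}$ is periodic and vanishes outside $\Omega$.
The surfaces $\Gamma[\lambda]=\Theta_\lambda(\Gamma)$ satisfy
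\[
 \sigma H+W=\lambda
\]
and have strictly positive normal velocity with respect to $\lambda$.
\end{enumerate}
We write $Y=\Omega_1$, $Y^\pm=\Omega_1^\pm$, and $Y^\pm[\lambda]=\Theta_\lambda(Y^\pm)$.
Problem \eqref{Pe} is posed in $\e\Omega_N\subset\T$.
Its interface is described as $\Gamma_\e(t)=\e\Gamma[h_\e(t)]$, where
\[
 \Gamma[h]=\{\Theta_{h(\gamma)}(\gamma):\gamma\in\Gamma_N\}\qquad\text{for }h\colon\Gamma_N\to J.
\]
Thus $h(\gamma)$ labels the equilibrium on which the interface point over $\gamma$ lies.

For functions on $\Gamma_N$, $\|\cdot\|_r$ is the $H^r$ norm and $\pair\cdot\cdot$ the $L^2$ pairing.
For functions on $\Omega_N$, $\|\cdot\|_r$ is the norm of $H^r(\Omega_N^-)\oplus H^r(\Omega_N^+)$, and smoothness is understood on each closed phase.
These norms are not divided by the volume, so they dominate the norms on every single cell.
The data are subject to two hypotheses.
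\begin{enumerate}[label=\textbf{(H\arabic*)},ref=(H\arabic*),leftmargin=3em]
\item\label{H1} \emph{(Macroscopic solution.)} The pair $p^\pm$ is a smooth solution of \eqref{P0} on $[0,T]\times\T$, with the coefficients \eqref{eq:K} below, and $\lambda=p^--p^+$ takes values in $J$.
\item\label{H2} \emph{(Initial interface.)} For some smooth function $h^{\rm in}$ on $\T\times\Gamma_1$, the initial height satisfies
\[
 \bigl\|h_{\e,0}-\lambda(0,\e\,\cdot)-\e h^{\rm in}(\e\,\cdot,\cdot)\bigr\|_4\le\e^2 .
\]
\end{enumerate}
The simplest choice is $h_{\e,0}(\gamma)=\lambda(0,\e\gamma)$.

\subsection{Fixed-domain formulation and solution concept}

We use the cell variables $y=x/\e$ and $\tau=t/\e^2$, in which the velocity is $\e u_\e$.
Then \eqref{Pe} becomes the same system on $\Omega_N$ with viscosities $\mu^\pm$, surface tension $\sigma$, and forces $\e f^\pm$.

A height $h$ is \emph{admissible} if it has an extension to $\T_N$ for which $y\mapsto\Theta_{h(y)}(y)$ is a $C^2$-diffeomorphism.
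This holds if the extension is $C^2$, stays in a fixed compact subset of $J$, and has small gradient: the map is then a local diffeomorphism of $\T_N$ homotopic to the identity.

Let $m(\gamma,\lambda)\,d\gamma\,d\lambda$ be the volume element swept out by the surfaces $\Gamma[\lambda]$.
By \ref{A3}, $m>0$.
We extend $m$ to a smooth positive periodic function of $y\in\R^3$, fix $\lambda_*\in J$, and put
\[
 b(y,\lambda)=\int_{\lambda_*}^\lambda m(y,s)\,ds,\qquad \eta(y)=b(y,h(y)),\qquad \Theta^\eta(y)=\Theta_{h(y)}(y).
\]
We use $\eta$ as the unknown, since the normal velocity of $\Gamma[h]$ times its area element equals $\partial_\tau\eta\,d\gamma$.

We pull back the pressure by $\Theta^\eta$.
Vector fields $z$ are pulled back by the Piola transformation $z\mapsto\det(D\Theta^\eta)(D\Theta^\eta)^{-1}z\circ\Theta^\eta$, which preserves solenoidality and normal fluxes.
The transformed problem is to find $\eta$, $u\in H_0^1(\Omega_N)^3$, and $p$ with
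\begin{equation}\tag{$\widehat P_\e$}\label{Ph}
\begin{gathered}
 a_\eta(u,\varphi)-\int p\dive\varphi+\pair{\cC(\eta)}{\varphi\cdot\nu}=\e\ell_\eta(\varphi)\qquad\bigl(\varphi\in H_0^1(\Omega_N)^3\bigr),\\
 \dive u=0\ \text{ in }\Omega_N,\qquad \partial_\tau\eta=u\cdot\nu\ \text{ on }\Gamma_N .
\end{gathered}
\end{equation}
Here $a_\eta$ is the pullback of $\int2\mu^\pm e(u):e(\varphi)$, and $\ell_\eta(\varphi)=\sum_\pm\int_{\Omega_N^\pm}f^\pm\cdot D\Theta^\eta\varphi$.
The function $\cC(\eta)$ is the pullback of $\sigma H+W$ and depends only on $\eta|_\Gamma$.
We write $\cV_N$ for the solenoidal fields in $H_0^1(\Omega_N)^3$.

A \emph{load} is a functional $F(\varphi)=\int_{\Omega_N}F^1:\nabla\varphi+F^0\cdot\varphi$, and we put $\|F\|_r=\|F^1\|_r+\|F^0\|_{r-1}$.
If $\xi$ is the trace of a function on $\Omega_N^-$, then $\pair\xi{\varphi\cdot\nu}=\int_{\Omega_N^-}\xi\dive\varphi+\nabla\xi\cdot\varphi$ is a load.
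We use the following structure:
\begin{itemize}
\item $a_\eta(u,\cdot)$ is a load whose entries are smooth functions of $(y,\eta,\nabla\eta,\nabla^2\eta,u,\nabla u)$, linear in $(u,\nabla u)$;
\item the entries of $\ell_\eta$, and $\cC(\eta)$, are smooth functions of $(y,\eta,\nabla\eta,\nabla^2\eta)$.
\end{itemize}
Finally, we fix a linear extension operator $E\colon H^r(\Gamma_N)\to H^{r+1/2}(\T_N)$, $r\ge1/2$.
It is built from a periodic partition of unity, so it commutes with integer translations and is bounded uniformly in $N$.

\begin{definition}[Strong microscopic solution]
A strong solution of \eqref{Pe} on $[0,T]$ is a family of admissible heights
\[
 h_\e\in C([0,T];H^4(\Gamma_N))\cap L^2(0,T;H^{9/2}(\Gamma_N))\cap H^1(0,T;H^{7/2}(\Gamma_N))
\]
with $h_\e(0)=h_{\e,0}$ and $V=u_\e\cdot n$, where $(u_\e,p_\e)(t)$ is the weak solution of the Stokes system in \eqref{Pe} for the interface $\e\Gamma[h_\e(t)]$.
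\end{definition}

\subsection{Main results}

\paragraph{Existence on the macroscopic time scale.}
The first result states that the interface stays regular and close to local equilibrium.

\begin{theorem}[Uniform existence]\label{thm:existence}
Assume \ref{A1}--\ref{A3}, \ref{H1}, and \ref{H2}.
For all sufficiently small $\e$, Problem \eqref{Pe} has a unique strong solution on $[0,T]$, and
\[
 \sup_{0\le t\le T}\|h_\e(t)-\lambda(t,\e\,\cdot)\|_{C^2(\Gamma_N)}\le C\e .
\]
\end{theorem}

\paragraph{Homogenization.}
Let $\cV^0[\lambda]$ be the space of solenoidal fields in $H_0^1(Y)^3$ that are tangential on $\Gamma[\lambda]$.
For $G=(G^-,G^+)\in\R^6$, let $U=U_\lambda[G]\in\cV^0[\lambda]$ solve
\begin{equation}\label{eq:cellU}
 \sum_\pm\int_{Y^\pm[\lambda]}2\mu^\pm e(U):e(\varphi)=\sum_\pm G^\pm\cdot\int_{Y^\pm[\lambda]}\varphi\qquad(\varphi\in\cV^0[\lambda]).
\end{equation}
The effective coefficients are
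\begin{equation}\label{eq:K}
 \theta(\lambda)=|Y^-[\lambda]|,\qquad (K(\lambda)G)^\pm=\int_{Y^\pm[\lambda]}U_\lambda[G].
\end{equation}
By Lemma~\ref{lem:macro}, $\theta'>0$ and $K$ is symmetric and positive definite.

\begin{theorem}[Homogenization]\label{thm:hom}
Let $G^\pm=f^\pm-\nabla p^\pm$ and $r_\e(t)=\e+e^{-ct/\e^2}$ with a sufficiently small $c>0$.
The solution of Theorem~\ref{thm:existence} satisfies, for all $t\in[0,T]$:
\begin{enumerate}[label=(\roman*)]
\item \underline{Velocity:} $\bigl|u_\e(t,x)-U_{\lambda(t,x)}[G(t,x)](x/\e)\bigr|\le Cr_\e(t)$ in the whole pore space.
\item \underline{Pressures:} after adding a function of time to $p_\e$, we have $|p_\e(t,x)-p^\pm(t,x)|\le Cr_\e(t)$ in $\Omega_\e^\pm(t)$.
\item \underline{Saturation and fluxes:} for every $\psi$ with $\|\psi\|_{C^1(\T)}\le1$,
\[
 \Bigl|\int_{\Omega_\e^-(t)}\psi-\int_\T\theta(\lambda)\psi\Bigr|\le C\e,\qquad
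 \Bigl|\int_{\Omega_\e^\pm(t)}u_\e\psi-\int_\T q^\pm\psi\Bigr|\le Cr_\e(t).
\]
\end{enumerate}
\end{theorem}

\paragraph{The geometric hypothesis.}
Assumption \ref{A3} is a stability condition, as the next result shows.
It is proved in Appendix~\ref{app:branch}.
We write $\mathrm{II}$ for the second fundamental form.

\begin{proposition}\label{prop:branch}
Assume \ref{A1}.
\begin{enumerate}[label=(\roman*)]
\item Let $\Gamma$ satisfy \ref{A2} and $\sigma H+W=\lambda_*$.
If $\int_{\Gamma_1}\sigma|\nabla_\Gamma\zeta|^2+(\partial_\nu W-\sigma|\mathrm{II}|^2)\zeta^2>0$ for all $\zeta\in H^1(\Gamma_1)\setminus\{0\}$, then \ref{A3} holds on an interval around $\lambda_*$.
\item Let $\partial\Omega$ be connected and $W=\alpha\operatorname{dist}(\cdot,\partial\Omega)^{-3}$ near $\partial\Omega$, with $\alpha>0$.
Then a surface as in (i) exists for every sufficiently large $\lambda_*$.
\end{enumerate}
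\end{proposition}

\begin{remark}[Interpretation of the limit problem]
\begin{enumerate}[label=(\arabic*)]
\item The capillary pressure curve is the inverse of $\theta$.
The off-diagonal blocks of $K$ describe the drag that one fluid exerts on the other; Muskat's original law omits them.
\item The exponential term in $r_\e$ accounts for the initial relaxation.
A shape error of order $\e$ produces a force as large as the macroscopic pressure gradient.
\item Eliminating $p^+$ as in Lemma~\ref{lem:macro} turns \eqref{P0} into a nonlocal quasilinear parabolic equation for $\lambda$.
The usual energy method then gives \ref{H1} for some $T>0$ and any smooth initial value in $J$.
The theorems place no restriction on $T$.
\end{enumerate}
\end{remark}

\section{Analysis of the \texorpdfstring{$\e$}{epsilon}-problem}\label{sec:analysis}

We show that every sufficiently accurate approximate solution of \eqref{Ph} is shadowed by an exact one for $0\le\tau\le T/\e^2$.
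We first prove the stability of the cell problem, then solve the linearized equations on unit time intervals, and finally join these intervals by an energy estimate.
The symbol $O(\e^k)$ stands for a function that is bounded by $C\e^k$, uniformly in $\tau$, together with each of its $y$-derivatives.

\subsection{Stability of the driven cell problem}

A constant capillary pressure $\lambda$ drives the interface through the equation $\cC(\eta)=\lambda$, which is solved by $\eta=b(\cdot,\lambda)$.
Let $\cL_\lambda$ be the derivative of $\cC$ at this solution, and let $a_\lambda=a_{b(\cdot,\lambda)}$.
The next proof is Jacobi's classical substitution.

\begin{lemma}\label{lem:cell}
There is a smooth, periodic, positive definite tangential matrix field $A(\gamma,\lambda)$ such that, with $m=m(\cdot,\lambda)$,
\begin{equation}\label{eq:L}
 \cL_\lambda w=\frac1m\Bigl(w-\dive_\Gamma\bigl(A\nabla_\Gamma(w/m)\bigr)\Bigr).
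\end{equation}
In particular, $\cL_\lambda m=1$.
\end{lemma}

\begin{proof}
Differentiating $\cC(b(\cdot,\lambda))=\lambda$ gives $\cL_\lambda m=1$.
Consider the energy given by $\sigma$ times the area plus the integral of $W$ over the volume between $\Gamma$ and the interface.
Since $\eta$ measures displaced volume, $\cC$ is its $L^2(\Gamma)$-gradient, so $\cL_\lambda$ is symmetric.
Its principal part is that of the linearized mean curvature.
Hence $\zeta\mapsto m\cL_\lambda(m\zeta)$ has the form $-\dive_\Gamma(A\nabla_\Gamma\zeta)+k\zeta$ with $A>0$, and $\zeta=1$ gives $k=m$.
\end{proof}

Now let $\lambda$ be the function in \ref{H1}, and put
\[
 \eta^0(\tau,y)=b\bigl(y,\lambda(\e^2\tau,\e y)\bigr),\qquad a_\tau=a_{\eta^0(\tau)}.
\]
We define $\cL_\tau$ by \eqref{eq:L}, with $m$ and $A$ evaluated at $(\gamma,\lambda(\e^2\tau,\e\gamma))$.
Every cell contains a ball of solid.
Korn's and Poincar\'e's inequalities, together with \eqref{eq:L}, therefore give
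\begin{equation}\label{eq:coercive}
 a_\tau(v,v)\simeq\|v\|_1^2\quad(v\in H_0^1(\Omega_N)^3),\qquad \pair{\cL_\tau w}w\simeq\|w\|_1^2 .
\end{equation}
By local elliptic regularity and interpolation, $\cL_\tau\colon H^{s+2}\to H^s$ is an isomorphism for $s\ge-1$, uniformly in $N$.
The $\tau$-derivatives of the coefficients of $a_\tau$ and $\cL_\tau$ are $O(\e^2)$.

\subsection{Interface evolution with prescribed forcing}

We freeze $a=a_{\tau_0}$ and $\cL=\cL_{\tau_0}$.
For $\xi\in H^{-1/2}(\Gamma_N)$, we define $\cS\xi\in\cV_N$ and two surface operators by
\[
 a(\cS\xi,\varphi)=\pair\xi{\varphi\cdot\nu}\quad(\varphi\in\cV_N),\qquad \cK\xi=(\cS\xi)\cdot\nu,\qquad \cA=\cK\cL .
\]
For $N=1$, the same construction with $a_\lambda$ and $\cL_\lambda$ gives $\cS_\lambda$, $\cK_\lambda$, and $\cA_\lambda$.

\begin{lemma}\label{lem:scale}
The operator $\cA$ is self-adjoint and nonnegative on $H^1(\Gamma_N)$ with the inner product $\pair{\cL\,\cdot}\cdot$.
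For $s\ge1$, the domain of $(1+\cA)^{s-1}$ is $H^s(\Gamma_N)$, and $\|(1+\cA)^{s-1}w\|_1\simeq\|w\|_s$.
The same holds for $\cA_\lambda$.
\end{lemma}

\begin{proof}
The form of $\cA$ is
\[
 \pair{\cK\cL w}{\cL w'}=a(\cS\cL w,\cS\cL w'),
\]
which is symmetric and nonnegative.
By Lemma~\ref{lem:stokes}(ii), $\|\cS\cL w\|_1+\|w\|_1\simeq\|w\|_{3/2}$.
So the form is closed on $H^{3/2}$, which proves self-adjointness and the case $s=3/2$.

For an integer $r\ge1$, the same lemma gives $\|\cA w\|_{r+1/2}+\|w\|_{3/2}\simeq\|w\|_{r+3/2}$, with one side finite if and only if the other is.
Induction yields the assertion for $s=r+3/2$, and interpolation yields it for all $s\ge1$.
\end{proof}

For an interval $I=[\tau_0,\tau_1]$ of length at most one, we use the norms
\begin{align*}
 \|(w,v)\|_I&=\sup_I\bigl(\|w\|_4+\|v\|_3\bigr)+\Bigl(\int_I\|w\|_{9/2}^2+\|v\|_4^2\Bigr)^{1/2},\\
 \|F\|_I&=\sup_I\|F\|_2+\Bigl(\int_I\|F\|_3^2\Bigr)^{1/2}.
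\end{align*}
Functions with finite norm are understood to be continuous in time in the norms under the supremum, and $v$ takes values in $\cV_N$.

\begin{lemma}\label{lem:window}
Let $w_0\in H^4(\Gamma_N)$ and $D:=\|F\|_I+\sup_I\|g\|_4<\infty$.
The problem
\[
 \partial_\tau w=v\cdot\nu+g,\qquad a(v,\varphi)+\pair{\cL w}{\varphi\cdot\nu}=F(\varphi)\quad(\varphi\in\cV_N),\qquad w(\tau_0)=w_0
\]
has a unique solution, and $\|(w,v)\|_I\le C(\|w_0\|_4+D)$.
If $I$ has length one, then also
\[
 \|w(\tau_1)\|_4\le C(\|w_0\|_1+D).
\]
\end{lemma}

\begin{proof}
Write $v=z-\cS\cL w$, where $z\in\cV_N$ is the Stokes velocity for the load $F$.
By Lemma~\ref{lem:stokes}(i), $\|(0,z)\|_I\le C\|F\|_I$.
The remaining equation is $\partial_\tau w+\cA w=z\cdot\nu+g$, and its right-hand side is bounded by $CD$ in $L^2(I;H^{7/2})$.

By Lemma~\ref{lem:scale} and the spectral theorem, the Duhamel integral is bounded by $CD$ in $C(I;H^4)\cap L^2(I;H^{9/2})$.
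The free solution is bounded there by $C\|w_0\|_4$, and $\|e^{-\cA}w_0\|_4\le C\|w_0\|_1$.
Lemma~\ref{lem:stokes}(i) then bounds $\cS\cL w$.
\end{proof}

\subsection{Nonlinear stability over \texorpdfstring{$\e^{-2}$}{many} relaxation times}

\begin{definition}\label{def:approx}
An \emph{approximate solution} is a family of triples $(\eta^a,u^a,p^a)$ on $[0,T/\e^2]$, one for each small $\e$, with the following properties.
The functions are smooth, $\eta^a$ on all of $\T_N$, and
\[
 u^a(\tau)\in\cV_N,\qquad \eta^a-\eta^0=O(\e),\qquad u^a=O(\e).
\]
They solve \eqref{Ph} with an additional load $F^a$ on the right-hand side and with $\partial_\tau\eta^a=u^a\cdot\nu+g^a$, where $\|F^a\|_3+\|g^a\|_4\le\e^4$.
\end{definition}

\begin{proposition}\label{prop:stab}
Given an approximate solution, let $\e$ be sufficiently small and $\|w_0\|_4\le\e^{3/2}$.
Then \eqref{Ph} with initial value $\eta^a(0)+w_0$ on $\Gamma_N$ has a unique strong solution on $[0,T/\e^2]$.
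It has the form $\eta=\eta^a+Ew$, $u=u^a+v$, where
\begin{equation}\label{eq:stab}
 \|w(\tau)\|_4+\|v(\tau)\|_3+[p(\tau)-p^a(\tau)]_2\le C\bigl(\|w_0\|_4+\e^2\bigr).
\end{equation}
The seminorm $[\,\cdot\,]_2$ is defined in \eqref{eq:osc}.
\end{proposition}

\begin{proof}
\emph{Step 1: Error equation.}
If $\|w\|_4$ and $\e$ are small, $\eta=\eta^a+Ew$ is $C^1$-close to $\eta^0$ and hence corresponds to an admissible height.
Problem \eqref{Ph} is then equivalent to
\begin{equation}\label{eq:error}
 \partial_\tau w=v\cdot\nu-g^a,\qquad a_\tau(v,\varphi)+\pair{\cL_\tau w}{\varphi\cdot\nu}=\cN(\varphi)-F^a(\varphi)\quad(\varphi\in\cV_N),
\end{equation}
where
\begin{multline*}
 \cN(\varphi)=a_\tau(v,\varphi)-a_\eta(u^a+v,\varphi)+a_{\eta^a}(u^a,\varphi)+\e(\ell_\eta-\ell_{\eta^a})(\varphi)\\
 +\pair{\cL_\tau w-\cC(\eta)+\cC(\eta^a)}{\varphi\cdot\nu}.
\end{multline*}
In the last term, we extend the coefficient functions from $\Gamma_N$ to a collar and cut off.
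Then $\cN$ is a load built from smooth functions of $\zeta=(Ew,\nabla Ew,\nabla^2Ew,v,\nabla v)$ that vanish at $\zeta=0$.

Their $\zeta$-derivatives at $\zeta=0$ are $O(\e)$, for three reasons.
The coefficients of $a_{\eta^a}-a_\tau$ are $O(\e)$.
The derivative of $a_\eta(u^a,\cdot)$ with respect to $\eta$ is linear in $u^a=O(\e)$.
The coefficients of $\cC'(\eta^a)-\cL_\tau$ are $O(\e)$, because $\eta^a-\eta^0$ and the $y$-derivatives of $\lambda(\e^2\tau,\e y)$ are.

The norm of $\zeta$ in $C(I;H^2)\cap L^2(I;H^3)$ is at most $C\|(w,v)\|_I$.
Thus Lemma~\ref{lem:product} gives, for small pairs $z_i=(w_i,v_i)$,
\begin{equation}\label{eq:lip}
 \|\cN(z_1)-\cN(z_2)\|_I\le C\bigl(\e+\|z_1\|_I+\|z_2\|_I\bigr)\|z_1-z_2\|_I .
\end{equation}
If we freeze $a_\tau$ and $\cL_\tau$ at the left endpoint of $I$, both in \eqref{eq:error} and in $\cN$, the coefficients change by $O(\e^2)$ and \eqref{eq:lip} remains true.

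\emph{Step 2: One unit of time.}
Let $j$ be an integer, $I=[j,j+1]\cap[0,T/\e^2]$, and suppose $X_j:=\|w(j)\|_4\le\e$.
By Lemma~\ref{lem:window} and \eqref{eq:lip}, the frozen form of \eqref{eq:error} defines a contraction on a ball $\|(w,v)\|_I\le\delta$, with $\delta$ independent of $\e$ and $j$.
Its fixed point satisfies
\begin{equation}\label{eq:unit}
 \|(w,v)\|_I\le C(X_j+\e^4),\qquad \|\cN\|_I\le C\e(X_j+\e^4).
\end{equation}
Put $\mathcal E(\tau)=\pair{\cL_\tau w}w$.
If $j+1\le T/\e^2$, the second estimate of Lemma~\ref{lem:window} and \eqref{eq:coercive} give
\begin{equation}\label{eq:smoothing}
 X_{j+1}^2\le C\bigl(\mathcal E(j)+\e^2X_j^2+\e^8\bigr).
\end{equation}

\emph{Step 3: Energy estimate.}
We test \eqref{eq:error} with $\varphi=v$ and obtain
\[
 \mathcal E'+2a_\tau(v,v)=\pair{(\partial_\tau\cL_\tau)w}w+2(\cN-F^a)(v)-2\pair{\cL_\tau w}{g^a}.
\]
By \eqref{eq:coercive} and Young's inequality, the load is absorbed by the dissipation:
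\[
 \mathcal E'\le C\bigl(\e^2\|w\|_1^2+\|\cN\|_2^2+\e^8+\e^4\|w\|_1\bigr).
\]
With \eqref{eq:unit}, this yields $\mathcal E(j+1)\le\mathcal E(j)+C\e^2(X_j^2+\e^4)$.
Suppose that $X_i\le\e$ for all $i\le j$.
Summing over at most $T/\e^2$ steps and using \eqref{eq:smoothing}, we get
\[
 X_{j+1}^2\le C\Bigl(X_0^2+\e^4+\e^2\sum_{i\le j}X_i^2\Bigr).
\]
The discrete Gronwall inequality gives $X_{j+1}\le C(X_0+\e^2)$, which is less than $\e$ for small $\e$.
So the construction continues up to $T/\e^2$, and \eqref{eq:unit} proves the bounds on $w$ and $v$.
The pair $(v,p-p^a)$ solves the Stokes problem for $a_\tau$ with the load $\cN-F^a-\pair{\cL_\tau w}{(\cdot)\cdot\nu}$.
Lemma~\ref{lem:stokes}(i) with $r=2$ completes the proof of \eqref{eq:stab}.

\emph{Step 4: Uniqueness.}
Let a second strong solution, with error $\hat w$, agree with ours up to time $\tau_0$.
On a short interval $I$ starting at $\tau_0$, the norm $\|(\hat w,0)\|_I$ is at most $\e$.
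For this fixed $\hat w$, the second equation in \eqref{eq:error} is a contraction for $v$, by \eqref{eq:lip} and Lemma~\ref{lem:stokes}(i).
Its fixed point $\hat v$ has norm at most $C\e$.
It belongs to the second solution, because the weak Stokes velocity for a given interface is unique.
Hence $(\hat w,\hat v)$ lies in the ball of Step~2 for this interval and coincides with $(w,v)$.
\end{proof}

\section{Homogenization}

It remains to construct an approximate solution with the prescribed initial interface.
Its terms solve periodic cell problems in which $(t,x)$ is a parameter and $\lambda=\lambda(t,x)$.
We treat the slow part first, then the initial layer, and then assemble the two.

\subsection{Effective mobility and the linearized limit problem}

Let $\varphi\in\cV_1$ satisfy $\varphi\cdot\nu=0$ on $\Gamma_1$.
Since $\Theta_\lambda-\mathrm{id}$ is periodic, an integration by parts gives
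\begin{equation}\label{eq:flux}
 \int_{Y^\pm}D\Theta_\lambda\,\varphi=\int_{Y^\pm}\varphi .
\end{equation}
So the Piola transformation preserves the integral of such fields over each phase.
Consequently, the pullback of $U_\lambda[G]$ is the solution of Lemma~\ref{lem:periodic}(ii) for the load $\sum_\pm G^\pm\cdot\int_{Y^\pm}\varphi$ and $d=g=0$.
Its integrals over $Y^\pm$ are $(K(\lambda)G)^\pm$.

\begin{lemma}\label{lem:macro}
The functions $\theta$ and $K$ are smooth, $\theta'=\int_{\Gamma_1}m>0$, and $K$ is symmetric and positive definite.
For smooth coefficients $k$, $c^\pm$, $k^\pm$ on $[0,T]\times\T$, the system
\begin{equation}\label{eq:lin}
 \mp\partial_t\bigl(\theta'(\lambda)\vartheta+k\bigr)+\dive\bigl(-(K(\lambda)\nabla\pi)^\pm+c^\pm\vartheta+k^\pm\bigr)=0,\qquad \vartheta=\pi^--\pi^+,
\end{equation}
has a smooth solution $\pi=(\pi^-,\pi^+)$ on $[0,T]\times\T$ for every smooth initial value $\vartheta(0)$.
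\end{lemma}

\begin{proof}
The formula for $\theta'$ is the definition of $m$, and $K$ is smooth by Lemma~\ref{lem:periodic}(ii).
By \eqref{eq:cellU},
\[
 G'\cdot KG=\sum_\pm\int_{Y^\pm[\lambda]}2\mu^\pm e(U_\lambda[G]):e(U_\lambda[G']).
\]
If $G\cdot KG=0$, then $U_\lambda[G]=0$, and the test fields of Lemma~\ref{lem:periodic}(i) give $G=0$.

The sum of the two equations in \eqref{eq:lin} is a uniformly elliptic equation for $\pi^+$ in divergence form, whose matrix is the sum of the four blocks of $K$.
It determines a mean-free $\pi^+$ as an affine function of $\vartheta$, with $\|\nabla\pi^+\|_{L^2}\le C(1+\|\vartheta\|_{H^1})$.
What remains is a linear evolution equation for $\vartheta$.

Testing it with $\vartheta$ amounts to testing the two equations with $\pi^-$ and $\pi^+$.
This produces $\int K\nabla\pi\cdot\nabla\pi\ge c\|\nabla\vartheta\|_{L^2}^2$, while the other spatial terms are bounded by $C(1+\|\vartheta\|_{L^2})(1+\|\vartheta\|_{H^1})$.
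So the equation for $\theta'(\lambda)^{1/2}\vartheta$ satisfies G\aa rding's inequality, and Lions' theorem \cite[Chapter~XVIII]{DL} gives a solution in $C([0,T];L^2)\cap L^2(0,T;H^1)$.
Difference quotients in $x$ solve systems of the same form, which gives spatial regularity of every order.
Time regularity then follows from the equations.
\end{proof}

\subsection{The initial layer}

A function of $(t,\tau,x,y)$, with independent variables $t\in[0,T]$ and $\tau\ge0$, is called \emph{decaying} if it is smooth and each of its derivatives tends to zero exponentially as $\tau\to\infty$.

\begin{lemma}\label{lem:layer}
Let $F$ be a decaying load on $Y$.
Let $\zeta_0$ be smooth on $\T\times\Gamma_1$, with $\int_{\Gamma_1}\zeta_0(x,\cdot)=0$ for all $x$.
There are decaying $\zeta,u,p,\pi$, with $u\in\cV_1$ and $\pi$ independent of $y$, such that
\begin{gather*}
 a_\lambda(u,\varphi)-\int_Yp\dive_y\varphi+\pair{\cL_\lambda\zeta}{\varphi\cdot\nu}+\nabla_x\pi\cdot\int_Y\varphi=F(\varphi)\qquad(\varphi\in H_0^1(Y)^3),\\
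 \dive_x\int_Yu=0,\qquad \partial_\tau\zeta=u\cdot\nu,\qquad \zeta|_{\tau=0}=\zeta_0 .
\end{gather*}
\end{lemma}

\begin{proof}
\emph{Step 1: Reduction.}
For $e\in\R^3$, let $\chi_\lambda e\in\cV_1$ be the Stokes velocity for the load $e\cdot\int_Y\varphi$, and put $M_\lambda e=\int_Y\chi_\lambda e$.
The matrix $M_\lambda$ is positive definite by Lemma~\ref{lem:periodic}(i).
With the Stokes velocity $u_F$ for the load $F$, we must have $u=u_F-\cS_\lambda\cL_\lambda\zeta-\chi_\lambda\nabla_x\pi$.
The constraint on $u$ becomes
\[
 \dive_x(M_\lambda\nabla_x\pi)=\dive_x\Bigl(\int_Yu_F-\int_Y\cS_\lambda\cL_\lambda\zeta\Bigr),
\]
where $e\cdot\int_Y\cS_\lambda\cL_\lambda\zeta=\pair\zeta{\cL_\lambda(\chi_\lambda e\cdot\nu)}$.

Let $\mathcal X^s$ be the space of functions in $L^2(\T;H^s(\Gamma_1))$ with zero mean over $\Gamma_1$ for almost every $x$.
Solving for the mean-free $\pi$, we arrive at
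\begin{equation}\label{eq:layer}
 \partial_\tau\zeta+(\cA_\lambda+\mathcal B)\zeta=g .
\end{equation}
Here $g$ is decaying, and $\mathcal B$ is bounded from $\mathcal X^0$ to every $\mathcal X^s$, since $\chi_\lambda$ is smooth.
All terms have zero mean, being normal traces of fields in $\cV_1$.
By Lemma~\ref{lem:scale} and bounded perturbation, $-(\cA_\lambda+\mathcal B)$ generates a strongly continuous semigroup on $\mathcal X^s$ for $s\ge1$.

\emph{Step 2: Decay of the semigroup.}
Let $F=0$.
Testing with $u$ and integrating in $x$ removes $\pi$ and gives
\[
 \frac d{d\tau}\int_\T\pair{\cL_\lambda\zeta}\zeta=-2\int_\T a_\lambda(u,u).
\]
By Lemma~\ref{lem:periodic}(i), there is $\varphi\in\cV_1$ with $\varphi\cdot\nu=\zeta$, $\int_Y\varphi=0$, and $\|\varphi\|_1\le C\|\zeta\|_1$.
Testing with it gives $\pair{\cL_\lambda\zeta}\zeta=-a_\lambda(u,\varphi)$, and hence $\pair{\cL_\lambda\zeta}\zeta\le Ca_\lambda(u,u)$.
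So the semigroup decays exponentially in $\mathcal X^1$.

The same computation without $\pi$ shows that $e^{-\tau\cA_\lambda}$ decays on mean-free functions in $H^1$.
By Lemma~\ref{lem:scale}, it decays on mean-free functions in every $H^s$.
Duhamel's formula with the source $-\mathcal B\zeta$ now gives exponential decay of the full semigroup in every $\mathcal X^s$.

\emph{Step 3: Smoothness.}
For each half-integer $s\ge3/2$, the operator $\cA_\lambda+\mathcal B\colon\mathcal X^{s+1}\to\mathcal X^s$ depends smoothly on $t$ and on translations of $\lambda$ in $x$.
Difference quotients of $\zeta$ in $(t,x)$ therefore solve \eqref{eq:layer} with sources controlled by lower $(t,x)$-derivatives of $\zeta$ in $\mathcal X^{s+1}$.
By induction, all $(t,x)$-derivatives decay in every $\mathcal X^s$.
The equation controls the $\tau$-derivatives.
Finally, $\pi$, $u$, and the mean-free $p$ are decaying by elliptic regularity and Lemma~\ref{lem:stokes}(i).
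\end{proof}

\subsection{Construction of the approximate solution}

\begin{proposition}\label{prop:approx}
There is an approximate solution with $\|b(\cdot,h_{\e,0})-\eta^a(0)\|_4\le C\e^2$ on $\Gamma_N$ and
\begin{equation}\label{eq:leading}
 |u^a-\e\bar u_1|\le C\e(\e+e^{-c\tau}),\qquad |p^a-p^\pm|\le C(\e+e^{-c\tau})\quad\text{in }\Omega_N^\pm .
\end{equation}
Here $\bar u_1(t,x,\cdot)$ is the pullback of $U_{\lambda(t,x)}[G(t,x)]$, and $(t,x)=(\e^2\tau,\e y)$.
\end{proposition}

\begin{proof}
\emph{Step 1: The hierarchy.}
We make the ansatz
\[
 \eta=\eta_0+\sum_{j\ge1}\e^jE\eta_j,\qquad u=\sum_{j\ge1}\e^ju_j,\qquad p=\sum_{j\ge0}\e^jp_j,
\]
with coefficients that depend on $(t,\tau,x,y)$ and are periodic in $y$.
The operator $E$ acts in $y$, and $u_j\in H_0^1(Y)^3$.
Each coefficient is a sum $z=\bar z+\tilde z$ of a smooth $\tau$-independent part and a decaying part.
We take $\eta_0=b(y,\lambda(t,x))$, $\bar p_0=p^\pm$ in $Y^\pm$, and $\tilde p_0$ independent of $y$.

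In the strong form of \eqref{Ph}, we replace $\nabla$ by $\nabla_y+\e\nabla_x$ and $\partial_\tau$ by $\partial_\tau+\e^2\partial_t$, and expand in $\e$.
The order $\e^0$ vanishes because $\cC(\eta_0)=\lambda=p^--p^+$.
With $u_0=\eta_{-1}=0$, the order $\e^j$, $j\ge1$, reads, in weak form with respect to $y$,
\begin{equation}\label{eq:hier}
\begin{gathered}
 a_\lambda(u_j,\varphi)-\int_Yp_j\dive_y\varphi+\pair{\cL_\lambda\eta_j}{\varphi\cdot\nu}
 =-\int_Y\nabla_xp_{j-1}\cdot\varphi+R_j(\varphi)+\pair{\rho_j}{\varphi\cdot\nu},\\
 \dive_yu_j=-\dive_xu_{j-1},\qquad u_j\cdot\nu=\partial_\tau\eta_j+\partial_t\eta_{j-2}.
\end{gathered}
\end{equation}
The load $R_j$ comes from $a$ and $\ell$, and $\rho_j$ comes from $\cC$.
Both are polynomials, with smooth coefficients, in the derivatives of $E\eta_i$ and $u_i$ for $1\le i<j$.
In particular, $R_1=\ell_{\eta_0}$.

Since $u$ and the body force are of order $\e$, the function $\eta_j$ enters $R_{j+1}$ linearly and without $x$-derivatives.
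The barred parts have to solve \eqref{eq:hier} by themselves, and the remaining terms are decaying.
Finally, we expand the initial value as
\[
 b\bigl(\gamma,\lambda(0,x)+\e h^{\rm in}(x,\gamma)\bigr)\sim\eta_0|_{t=0}+\sum_{j\ge1}\e^j\eta_j^{\rm in}(x,\gamma),
\]
and require $\eta_j=\eta_j^{\rm in}$ at $t=\tau=0$.

\emph{Step 2: The slow part.}
By Lemma~\ref{lem:periodic}(ii), the barred system of order $j$ is solvable provided that
\begin{equation}\label{eq:comp}
 \mp\partial_t\int_{\Gamma_1}\bar\eta_{j-2}+\dive_x\int_{Y^\pm}\bar u_{j-1}=0 .
\end{equation}
We call this condition $(C_j)$.
When it holds, $\bar u_j$ is determined and does not depend on $\bar\rho_j$.
The pressure $\bar p_j$ is determined up to functions $\pi_j^\pm(t,x)$.
Since $\cL_\lambda$ is invertible and $\cL_\lambda m=1$, we have
\begin{equation}\label{eq:etaj}
 \bar\eta_j=\eta_j'+m\vartheta_j,\qquad \vartheta_j=\pi_j^--\pi_j^+,
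\end{equation}
with a known smooth function $\eta_j'$.

Condition $(C_1)$ is trivial.
By \eqref{eq:flux}, $\bar u_1$ is the pullback of $U_\lambda[G]$, so $(C_2)$ is exactly \eqref{P0}.

Now let $j\ge1$.
Suppose that the barred terms of order less than $j$ are known, that $(C_j)$ holds, and that the resulting $\bar u_j$ satisfies $(C_{j+1})$.
Then $\bar u_{j+1}$ is defined for every choice of $\pi_j$.
It depends on $\pi_j$ only through the load $-\sum_\pm\nabla_x\pi_j^\pm\cdot\int_{Y^\pm}\varphi$ and through the term of $\bar R_{j+1}$ that is linear in $m\vartheta_j$.
Hence
\[
 \int_{Y^\pm}\bar u_{j+1}=-(K(\lambda)\nabla_x\pi_j)^\pm+c^\pm\vartheta_j+k^\pm
\]
with known smooth $c^\pm$ and $k^\pm$.
By \eqref{eq:etaj}, condition $(C_{j+2})$ has the form \eqref{eq:lin}.
Lemma~\ref{lem:macro} solves it once $\vartheta_j(0)$ is chosen, which we do in the next step.

\emph{Step 3: The layer.}
Suppose in addition that the decaying terms of order less than $j$ are known, except for a $y$-independent summand of $\tilde p_{j-1}$, and that $\dive_x\int_Y\tilde u_{j-1}=0$.
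This holds for $j=1$.
By Lemmas~\ref{lem:stokes}(i) and \ref{lem:periodic}(i), there is a decaying $u^\sharp\in H_0^1(Y)^3$ with
\[
 \dive_yu^\sharp=-\dive_x\tilde u_{j-1},\qquad \int_Yu^\sharp=0 .
\]
We set $\eta^\sharp=-\int_\tau^\infty(u^\sharp\cdot\nu-\partial_t\tilde\eta_{j-2})\,d\tau'$, which is also decaying.
Since $\int_{\Gamma_1}m>0$, we can choose $\vartheta_j(0)$ such that
\[
 \zeta_0:=\bigl(\eta_j^{\rm in}-\eta_j'-m\vartheta_j-\eta^\sharp\bigr)\big|_{t=\tau=0}
\]
has zero mean over $\Gamma_1$ for every $x$.
This completes the slow part of order $j$.

We now put $\tilde u_j=u^\sharp+u$ and $\tilde\eta_j=\eta^\sharp+\zeta$.
The decaying part of \eqref{eq:hier} becomes the system of Lemma~\ref{lem:layer} with a known decaying load, where $\pi$ is the missing summand of $\tilde p_{j-1}$.
That summand does not affect the equations of order $j-1$.
Solving with the initial value $\zeta_0$ gives $\eta_j=\eta_j^{\rm in}$ at $t=\tau=0$ and $\dive_x\int_Y\tilde u_j=0$.
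This closes the induction.

\emph{Step 4: Truncation.}
We keep the terms with $j\le8$ and evaluate them at $(t,x)=(\e^2\tau,\e y)$.
By Taylor's formula, \eqref{Ph} holds up to a load, a divergence $d$, and a normal flux that are $O(\e^9)$.
As there are $\e^{-3}$ cells, their norms $\|\cdot\|_r$ are at most $C_r\e^{15/2}$.

The truncated velocity lies in $H_0^1(\Omega_N)^3$, so $\int d=0$.
Lemma~\ref{lem:stokes}(i) gives $z\in H_0^1(\Omega_N)^3$ with $\dive z=d$ and $\|z\|_r\le C_r\e^{9/2}$ for every $r$.
Subtracting $z$ from the velocity yields an approximate solution for small $\e$.
The bounds \eqref{eq:leading} follow from the form of the expansion.
The bound on the initial value follows from the matching and \ref{H2}.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:existence} and \ref{thm:hom}}

We apply Proposition~\ref{prop:stab} to the approximate solution of Proposition~\ref{prop:approx}.
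This gives a unique strong solution on $[0,T]$, and the right-hand side of \eqref{eq:stab} is at most $C\e^2$.
By Sobolev embedding in each cell, $\eta-\eta^0$ is bounded by $C\e$ in $C^2(\T_N)$.
Inverting $\eta=b(\cdot,h)$ proves Theorem~\ref{thm:existence}.

Similarly, $|u-\e\bar u_1|\le C\e r_\e(t)$.
At a point $y$, the map $\Theta^\eta$ and its derivative differ by at most $C\e$ from $\Theta_\lambda$ and $D\Theta_\lambda$ with $\lambda=\lambda(t,\e y)$.
The function $U_\lambda[G](y)$ is Lipschitz in $(\lambda,G,y)$, because its pullback is continuous across $\Gamma$ and smooth on each side.
Undoing the Piola transformation and dividing by $\e$ proves (i).

By \eqref{eq:stab}, the oscillation of $p-p^a$ on each ball of the cover in \eqref{eq:osc} is at most $C\e^2$.
Since $\Omega$ is connected and periodic, any two points of $\Omega_N$ are joined by a chain of at most $CN$ such balls that overlap in $\Omega$.
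So the total oscillation is at most $C\e$, and \eqref{eq:leading} gives (ii).

Finally, consider a cube of side $\e$ of the lattice, with corner $x_k$.
In this cube, $\Omega_\e^\pm(t)$ differs from $\e\Theta_{\lambda(t,x_k)}(\Omega^\pm)$ by a set of volume at most $C\e^4$.
Summing over the cubes and using (i) and \eqref{eq:K} proves (iii).\qed

\appendix
\section{Auxiliary results}

We collect the estimates that have to be uniform in the number of cells, and the basic facts about the periodic cell problems.
We use Bogovski\u\i's theorem \cite[Section~III.3]{Galdi}: on a bounded connected Lipschitz domain, every mean-free $d\in L^2$ is the divergence of a field in $H_0^1$ with norm at most $C\|d\|_{L^2}$.

\subsection{Stokes estimates}

We cover $\overline\Omega$ by a periodic, locally finite family of small balls $B$.
We choose it such that $B$ and the doubled ball $2B$ meet $\Omega$ and $\Omega^\pm$ in connected Lipschitz domains or not at all.
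With the norms restricted to $B$, we put
\begin{equation}\label{eq:osc}
 [p]_r^2=\sum_B\inf_{k\in\R}\|p-k\|_{r,B}^2,
\end{equation}
where the sum runs over the balls in $\T_N$.

\begin{lemma}\label{lem:stokes}
Let $a=a_\tau$, or let $N=1$ and $a=a_\lambda$.
Let $r\ge1$ be an integer.
\begin{enumerate}[label=(\roman*)]
\item For a load $F$ and a mean-free $d$, the problem $a(v,\varphi)-\int p\dive\varphi=F(\varphi)$, $\dive v=d$, has a solution with $v\in H_0^1(\Omega_N)^3$.
It is unique up to a constant in $p$, and
\[
 \|v\|_{r+1}+[p]_r\le C\bigl(\|F\|_r+N^3\|d\|_r\bigr).
\]
\item For $\xi\in H^{-1/2}(\Gamma_N)$,
\[
 \|\cS\xi\|_1+\|\xi\|_{-1}\simeq\|\xi\|_{-1/2},\qquad
 \|\cK\xi\|_{r+1/2}+\|\xi\|_{-1/2}\simeq\|\xi\|_{r-1/2}.
\]
In the second relation, either side is finite if the other is.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Weak solutions.}
Split $d$ by a periodic partition of unity.
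Move the integrals of the pieces along a spanning tree of the overlapping balls, using fixed bump functions in the overlaps.
There are at most $CN^3$ edges, and each carries at most $\|d\|_{L^1}\le CN^{3/2}\|d\|_0$.
Bogovski\u\i's theorem on each ball then gives $z\in H_0^1(\Omega_N)^3$ with $\dive z=d$ and $\|z\|_1\le CN^3\|d\|_0$.
With \eqref{eq:coercive} and the Lax--Milgram lemma, this gives solvability and $\|v\|_1\le C(\|F\|_1+N^3\|d\|_0)$.

\emph{Regularity.}
Up to a diffeomorphism with uniformly bounded derivatives, we deal with the Stokes system with no slip on $\partial\Omega$ and continuous velocity across $\Gamma$.
On $\Gamma$ we may regard as given either (a) the jump of the stress, or (b) the jump of the tangential stress and the normal velocity.
In both cases the complementing condition holds.
Indeed, for the homogeneous flat model problem, the interface term in the energy identity vanishes, so every decaying solution is zero.

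By the regularity theory for such elliptic systems \cite{ADN} (see also \cite{PS} for transmission problems), weak solutions are regular and satisfy, for all $k\in\R$,
\[
 \|v\|_{r+1,B}+\|p-k\|_{r,B}\le C\bigl(D_{2B}+\|v\|_{1,2B}+\|p-k\|_{0,2B}\bigr).
\]
In case (a), $D_{2B}=\|F\|_{r,2B}+\|d\|_{r,2B}$.
In case (b), applied to $v=\cS\xi$, we have $D_{2B}=\|v\cdot\nu\|_{r+1/2,2B}$.

Take for $k$ the mean of $p$ over $2B\cap\Omega$.
By Bogovski\u\i's theorem, the last term is bounded by $\|v\|_{1,2B}$ and the local $H^{-1}$ norm of the right-hand side.
We square and sum over $B$.
Case (a) gives (i) and the bound on $\cK\xi$.
Case (b) bounds the stress on both sides of $\Gamma$, and hence its normal jump $\xi$.

\emph{The first relation in (ii).}
The upper bound for $\cS\xi$ follows from the trace theorem.
For the converse, let $\psi\in H^{1/2}(\Gamma_N)$.
Localizing and subtracting multiples of fixed bump functions, we write $\psi=\psi'+\sum_B\psi_B$.
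Here $\|\psi'\|_1\le C\|\psi\|_0$, and $\psi_B$ is mean-free with compact support in $B\cap\Gamma$.
We extend $\psi_B\nu$ to $H_0^1(B\cap\Omega)^3$ and remove the divergence separately in $B\cap\Omega^\pm$.
The sum is a field $\varphi\in\cV_N$ with $\varphi\cdot\nu=\psi-\psi'$ and $\|\varphi\|_1\le C\|\psi\|_{1/2}$.
The claim follows from $\pair\xi\psi=a(\cS\xi,\varphi)+\pair\xi{\psi'}$.
\end{proof}

\subsection{Periodic cell problems}

\begin{lemma}\label{lem:periodic}
\begin{enumerate}[label=(\roman*)]
\item Every $e\in\R^3$ is the integral of a smooth solenoidal field with compact support in $Y^-$, and likewise in $Y^+$.
Every mean-free $\psi\in H^{1/2}(\Gamma_1)$ is the normal trace of some $\varphi\in\cV_1$ with $\int_Y\varphi=0$ and $\|\varphi\|_1\le C\|\psi\|_{1/2}$.
\item Let $F$, $d$, $g$ be smooth, with $\int_{Y^\pm}d=\mp\int_{\Gamma_1}g$.
There are smooth $v\in H_0^1(Y)^3$, $p$, and $\xi$ such that
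\[
 a_\lambda(v,\varphi)-\int_Yp\dive\varphi+\pair\xi{\varphi\cdot\nu}=F(\varphi),\qquad \dive v=d,\qquad v\cdot\nu=g .
\]
The field $v$ is unique.
The pressure is unique up to constants $\pi^\pm$ in $Y^\pm$, and adding them changes $\xi$ by $\pi^--\pi^+$.
With $p$ mean-free in each phase, the solution depends smoothly on $\lambda$ and on any parameters in the data.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Since $\Omega^\pm$ is connected, it contains a curve from a point $y$ to $y+e_i$.
This curve is closed in $Y^\pm$, and its mollified tangent measure is solenoidal with integral $e_i$.
For the second claim, extend $\psi\nu$, remove the divergence in each of the connected sets $Y^\pm$, and correct the integral by the fields just constructed.

$(ii)$ Let $v'$ be the solution of Lemma~\ref{lem:stokes}(i) for $F$ and $d$.
Then $v=v'-\cS_\lambda\xi$, and we need $\cK_\lambda\xi=v'\cdot\nu-g$.
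The right-hand side is mean-free.
By (i), the form $\pair{\cK_\lambda\xi}\xi=a_\lambda(\cS_\lambda\xi,\cS_\lambda\xi)$ is coercive on $H^{-1/2}(\Gamma_1)/\R$, and it vanishes on constants.
So $\xi$ exists and is unique up to a constant.
It is smooth by Lemma~\ref{lem:stokes}(ii).
The effect of the constants follows from $\int_{Y^\pm}\dive\varphi=\mp\pair1{\varphi\cdot\nu}$.
The normalized problem is an isomorphism between fixed Sobolev spaces and depends smoothly on $\lambda$, so its inverse does as well.
\end{proof}

\subsection{A composition estimate}

\begin{lemma}\label{lem:product}
Let $|I|\le1$ and $\mathfrak B=C(I;H^2)\cap L^2(I;H^3)$, with the piecewise norms on $\Omega_N$.
Let $\Phi(\tau,y,\zeta)$ be continuous in $\tau$ and smooth in $(y,\zeta)$ near $\zeta=0$, with $(y,\zeta)$-derivatives that are continuous and bounded uniformly in $\e$.
If $\Phi(\tau,y,0)=0$ and $\partial_\zeta\Phi(\tau,y,0)=O(\e)$, then for small $\zeta_1,\zeta_2\in\mathfrak B$,
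\[
 \|\Phi(\zeta_1)-\Phi(\zeta_2)\|_{\mathfrak B}\le C\bigl(\e+\|\zeta_1\|_{\mathfrak B}+\|\zeta_2\|_{\mathfrak B}\bigr)\|\zeta_1-\zeta_2\|_{\mathfrak B}.
\]
\end{lemma}

\begin{proof}
Summing the local Sobolev inequalities over the balls gives
\[
 \|fg\|_2\le C\|f\|_2\|g\|_2,\qquad \|fg\|_3\le C\bigl(\|f\|_3\|g\|_2+\|f\|_2\|g\|_3\bigr).
\]
So $\mathfrak B$ is an algebra, uniformly in $N$.
In the same way, Moser's inequality gives $\|\partial_\zeta\Phi(\zeta)-\partial_\zeta\Phi(0)\|_{\mathfrak B}\le C\|\zeta\|_{\mathfrak B}$ for small $\zeta$.
Multiplication by $\partial_\zeta\Phi(0)$ has norm at most $C\e$.
The fundamental theorem of calculus yields the claim.
\end{proof}

\section{Stable branches of equilibria}\label{app:branch}

\begin{proof}[Proof of Proposition~\ref{prop:branch}]
$(i)$ The linearization of $\sigma H+W$ with respect to normal displacements is
\[
 \mathcal J=-\sigma\Delta_\Gamma-\sigma|\mathrm{II}|^2+\partial_\nu W .
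\]
It is positive definite on $\Gamma_1$.
The implicit function theorem gives a smooth family of periodic normal graphs solving $\sigma H+W=\lambda$ for $\lambda$ near $\lambda_*$.
Its normal velocity $\zeta$ at $\lambda_*$ satisfies $\mathcal J\zeta=1$.
Testing with the negative part of $\zeta$ shows $\zeta\ge0$.
At a zero of $\zeta$ we would have $\mathcal J\zeta\le0$, so $\zeta>0$, and this persists near $\lambda_*$.
Extending the normal displacements with a cutoff in a collar of $\Gamma$ defines $\Theta_\lambda$.

$(ii)$ Write $\lambda_*=\alpha\delta^{-3}$.
We look for the interface as a graph at distance $d=\delta+\delta^4\zeta$ from $\partial\Omega$, with $\Omega^+$ the film between the graph and the solid.
Its mean curvature is
\[
 H=\Delta d+k(\gamma,d,\nabla d):\nabla^2d+k'(\gamma,d,\nabla d),
\]
where the derivatives are taken on $\partial\Omega$, the functions $k$ and $k'$ are smooth, and $k(\gamma,0,0)=0$.
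Moreover, $d^{-3}=\delta^{-3}-3\zeta+\delta^3\zeta^2\varrho(\delta^3\zeta)$ with a function $\varrho$ that is smooth near zero.
The equation $\sigma H+W=\lambda_*$ becomes
\begin{equation}\label{eq:film}
 (3\alpha-\sigma\delta^4\Delta)\zeta=\sigma\bigl(k:\nabla^2d+k'\bigr)+\alpha\delta^3\zeta^2\varrho(\delta^3\zeta).
\end{equation}
On periodic functions, we use the norm $|\zeta|_\delta=\|\zeta\|_{H^4}+\delta^4\|\zeta\|_{H^6}$, which also controls $\delta^2\|\zeta\|_{H^5}$.
By the spectral theorem, the inverse of the operator on the left is bounded from $H^4$ to this norm, uniformly in $\delta$.

On a ball $|\zeta|_\delta\le R$, we have $\|d\|_{H^5}\le C_R\delta$ and $\|\nabla^2d\|_{H^4}\le CR$.
Since $H^4$ is an algebra, the right-hand side of \eqref{eq:film} differs from $\sigma k'(\cdot,0,0)$ by at most $C_R\delta$ in $H^4$, and its Lipschitz constant is at most $C_R\delta$.
Choosing first $R$ large and then $\delta$ small, we obtain a solution by contraction.
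It is smooth by elliptic regularity.

As $\delta\to0$, we have $d/\delta\to1$ uniformly and $d\to0$ in $C^3$.
So $|\mathrm{II}|$ stays bounded, whereas $\partial_\nu W=3\alpha\delta^{-4}(1+o(1))$.
This gives the positivity required in (i).
Finally, $\Omega^+$ is diffeomorphic to $\partial\Omega\times(0,1)$ and $\Omega^-$ to $\Omega$, so both phases are connected.
\end{proof}

\end{document}
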